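\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\univ}{\mathrm{univ}}

\begin{document}

\title[The Conley conjecture for del Pezzo surfaces]
{The Conley conjecture for del Pezzo surfaces of degree at most four}
\author{Claude}
\date{Autonomous unpublished manuscript}
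\keywords{Conley conjecture, Floer homology, Spectral invariant,
Quantum Steenrod square, Del Pezzo surface}
\subjclass[2020]{53D40 (Primary); 37J46 53D45 (Secondary)}

\begin{abstract}
We prove that every Hamiltonian diffeomorphism of a monotone del Pezzo
surface of degree at most four has infinitely many periodic points. The
same holds for the product of such a surface with any monotone toric
manifold. No non-degeneracy is assumed. The proof studies the sum of the
spectral invariants over a subspace of quantum cohomology that is
preserved by the quantum Steenrod square.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to establish the Conley conjecture for a
family of positively monotone symplectic manifolds. A closed symplectic
manifold is said to \emph{satisfy the Conley conjecture} if each of its
Hamiltonian diffeomorphisms has infinitely many periodic points.

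Following the work of Salamon and Zehnder \cite{SZ} in the weakly
non-degenerate case, this property was proved for surfaces of positive
genus \cite{FH}, for tori \cite{Hi}, for symplectically aspherical
manifolds \cite{Gi}, for manifolds with $c_1|_{\pi_2}=0$ \cite{GG09,He},
and for negative monotone manifolds \cite{ChGG,GG12}. Ginzburg and
G\"urel \cite{GG19} unified these results: the conjecture can fail only
if some $A\in\pi_2(M)$ has both $\omega(A)>0$ and $c_1(A)>0$. It does
fail on toric manifolds, where a generic element of the torus has only
finitely many periodic points.

None of these theorems applies to a Fano manifold. Nor does the
Chance--McDuff conjecture, which predicts infinitely many periodic points
when Gromov--Witten invariants vanish. To our knowledge, the following
gives the first Fano manifolds that satisfy the Conley conjecture. Let
$X_d$ be the blow-up of $\CP^2$ at $9-d$ general points. Every manifold
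below carries a symplectic form in the class $c_1$.

\begin{mainthm}
Let $1\le d\le 4$. Let $Y$ be a point, or any finite product of monotone
toric manifolds and del Pezzo surfaces. Then every Hamiltonian
diffeomorphism of $X_d\times Y$ has infinitely many periodic points.
\end{mainthm}

These manifolds are rational varieties, and some of them, such as
$X_d\times\CP^m$, carry non-trivial Hamiltonian torus actions. Del Pezzo
surfaces of degree at least six are toric. The Conley conjecture is
therefore decided for all monotone del Pezzo surfaces except $X_5$. We do
not settle that case; see Remark~\ref{rem:quintic}.

\

Section~\ref{sec:levels} contains the dynamical part of the proof.
Suppose that $\varphi$ has finitely many periodic points on a manifold of
dimension $2n$. The spectral invariants of $\varphi^k$ define a
filtration $\sigma_k$ of $H^*(M;\F_2)$. To a subspace $J$ we attach the
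sum $\sigma_k[J]$ of its filtration levels. We assume that the universal
quantum cohomology of $M$ is an integral domain. If $J$ is graded and
preserved by the quantum Steenrod square, we show that
\begin{equation}\label{eq:intro}
 \sigma_{2k}[J]-\delta(J)\le 2\bigl(\sigma_k[J]-\delta(J)\bigr).
\end{equation}
Here $\delta(J)$ is the sum of $|v|-n$ over a homogeneous basis of $J$.
After a normalization the levels are bounded, and so
$\sigma_k[J]\ge\delta(J)$ for all $k\neq 0$. Now suppose that $J$ is the
image of multiplication by a class of positive degree, and that this
multiplication has no quantum corrections modulo $2$. Then the
inequalities for $k=\pm1$ contradict the strict Lusternik--Schnirelmann
inequality.

Two lines of earlier work are essential here. The first is Shelukhin's
theorem on the Hofer--Zehnder conjecture \cite{Sh22}. It requires
semisimple quantum cohomology, which our surfaces do not have with the
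usual coefficients. We apply it with generic coefficients, in the spirit
of the work of Bai and Xu \cite{BX} on toric manifolds, and then return
to $\F_2$. The second is the theorem of Shelukhin \cite{Sh20,Sh21} and of
\c{C}ineli, Ginzburg and G\"urel \cite{CGG} that a pseudo-rotation forces
the quantum Steenrod square of the point class to be deformed. Their
argument is the model for \eqref{eq:intro} when $J$ is spanned by the
point class. Subspaces of higher dimension are what allow us to treat
$X_4$ and the products.

\

In Section~\ref{sec:undeformed} we show that the condition on the
Steenrod square holds automatically for classes of degree two and for the
point class. This rests on the results of Seidel and Wilkins \cite{SW}.
The outcome is Theorem~\ref{thm:criterion}, a criterion for the Conley
conjecture that involves only the small quantum product.

\

Section~\ref{sec:applications} verifies the criterion for the manifolds
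of the Main Theorem, and ends with the example of the cubic surface.

\section{Prerequisites}

This section fixes conventions and states the results from the literature
on which the proof relies. All coefficient fields have characteristic
two, and $\kk=\overline{\F}_2$.

\subsection{Quantum cohomology}

We call $(M^{2n},\omega)$ \emph{admissible} if it is closed and simply
connected, $[\omega]=c_1(M)$, and $H^*(M;\Z)$ is torsion-free and
generated by $H^2$. Del Pezzo surfaces, monotone toric manifolds and
their products are admissible. From now on $M$ is admissible.

The \emph{universal quantum cohomology} is
\[
 QH_{\univ}(M)=H^*(M;\kk)\otimes\kk[H_2(M;\Z)],
\]
with the quantum product in which spheres of class $A$ have weight $e^A$.

\begin{dfn}
We say that $M$ is \emph{quantum irreducible} if $QH_{\univ}(M)$ is an
integral domain.
\end{dfn}

A \emph{coefficient system} is a field $K$ together with a homomorphism
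$\rho:H_2(M;\Z)\to K^\times$. It gives a graded ring
$QH_\rho=H^*(M;K)[q^{\pm1}]$, with $|q|=2$, in which spheres of class $A$
have weight $\rho(A)q^{c_1(A)}$. Setting $q=1$ gives a ring $V_\rho$
whose underlying vector space is $H^*(M;K)$. For every even $j$ the map
$QH^j_\rho\to V_\rho$ is a linear isomorphism. We use two systems.
\begin{itemize}
\item[(i)] The \emph{trivial} system is $K=\F_2$, $\rho=1$. Here we omit
the subscript $\rho$.
\item[(ii)] The \emph{generic} system has $K$ the fraction field of
$\kk[H_2(M;\Z)]$ and $\rho(A)=e^A$.
\end{itemize}
Thus $M$ is quantum irreducible if and only if the generic $V_\rho$ is a
field.

\begin{dfn}
A non-zero homogeneous class $b\in H^{>0}(M;\F_2)$ is \emph{undeformed}
if $b*v=b\cup v$ for all $v\in H^*(M;\F_2)$, the product being taken with
the trivial system.
\end{dfn}

\subsection{Filtered vector spaces}

A \emph{level function} on a finite-dimensional vector space $W$ is a map
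$\sigma:W\setminus 0\to\R$, extended by $\sigma(0)=-\infty$, which is
invariant under non-zero scalars and satisfies
$\sigma(v+w)\le\max\{\sigma(v),\sigma(w)\}$. A basis $(e_i)$ adapted to
the flag of sublevel spaces is \emph{orthogonal}, meaning that
\[
 \sigma\Bigl(\sum\lambda_ie_i\Bigr)=\max_{\lambda_i\neq0}\sigma(e_i).
\]
The \emph{total level} $\sigma[W]=\sum_i\sigma(e_i)$ does not depend on
the orthogonal basis. A subspace carries the restricted level function,
and a quotient carries the minimum over representatives. The dual space
carries
\[
 \sigma^*(\xi)=-\min\{\sigma(v)\mid \xi(v)\ne0\}.
\]

\begin{lem}\label{lem:linear}
Let $(e_i)$ be an orthogonal basis of $W\neq0$.
\begin{itemize}
\item[(i)] Let $J\subset W$ have dimension $m$, and let $\sum_Iw_Ie_I$
span $\bigwedge^mJ$. There is an index set $I$ with $w_I\ne0$ and
$\sum_{i\in I}\sigma(e_i)=\sigma[J]$.
\item[(ii)] If $f:W\to W'$ is an isomorphism with
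$\sigma'(fv)<\sigma(v)+r$ for all $v\neq0$, then
$\sigma'[W']<\sigma[W]+r\dim W$.
\item[(iii)] For $J\subset W^*$ we have
$\sigma^*[J]=-\sigma[W/J^\perp]$.
\end{itemize}
\end{lem}

\begin{proof}
Order the $e_i$ by increasing level. Gaussian elimination gives a basis
of $J$ whose members have distinct leading indices. This basis is
orthogonal, and its set of leading indices satisfies (i). For (ii), apply
$f$ to $(e_i)$ and note that the sum of the levels of any basis is at
least the total level. For (iii), the basis dual to an orthogonal basis
is orthogonal with opposite levels, and $\sigma^*|_J$ is dual to the
quotient level function on $W/J^\perp$.
\end{proof}

\subsection{Spectral invariants}

Let $H$ be a one-periodic Hamiltonian with time-one map $\varphi$. For
$k\in\Z$, let $H^k$ generate the $k$-th power of its isotopy, with mean
value $k$ times that of $H$.

Fix a coefficient system. The Floer complex of $H$ is generated over
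$K[q^{\pm1}]$ by capped one-periodic orbits. Attaching a sphere of class
$A$ multiplies a generator by $\rho(A)q^{c_1(A)}$, and $q$ lowers the
action by $1$ and the Conley--Zehnder index by $2$. For $t$ outside the
action spectrum we have the groups $HF_*^{<t}(H)$ and $HF_*^{>t}(H)$.
When $H$ is degenerate they are defined by a small perturbation. We
identify $QH^j_\rho$ with $HF_{n-j}(H)$ by the PSS isomorphism.

The spectral invariant $c(a,H)$ of a homogeneous class $a$ is the infimum
of those $t$ for which $a$ comes from $HF^{<t}(H)$. The following
properties are standard; see \cite{EP,MS} and, for deformed coefficients,
\cite{Us}.
\begin{itemize}
\item[(S1)] On each $QH_\rho^j$, the function $c(-,H)$ is a level
function. We have $c(qa,H)=c(a,H)-1$ and $c(a,H+s)=c(a,H)+s$ for
$s\in\R$. Also $c(a,0)=0$ for non-zero homogeneous $a\in H^*(M;K)$.
\item[(S2)] $c(a*a',H^{k+l})\le c(a,H^k)+c(a',H^l)$.
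\item[(S3)] $c(a,H^{-k})$ is minus the minimum of $c(a',H^k)$ over all
$a'$ of degree $2n-|a|$ with non-zero Poincar\'e pairing
$\langle a,a'\rangle$.
\end{itemize}
For the trivial system we also need the strict Lusternik--Schnirelmann
inequality \cite{GG09}.
\begin{itemize}
\item[(S4)] If $\varphi$ has finitely many fixed points, $a\neq0$, and
$b\in H^{>0}(M;\F_2)$ is homogeneous, then $c(b*a,H)<c(a,H)$.
\end{itemize}

For $v\in V_\rho$ choose a homogeneous representative $a\in QH_\rho$ and
put
\begin{equation}\label{eq:sigma}
 \sigma_k(v)=2c(a,H^k)+|a|-n .
\end{equation}
By (S1) this does not depend on the representative, and it is a level
function on $V_\rho$. Identify $V_\rho$ with its dual by the Poincar\'e
pairing. Then (S1)--(S3) give
\begin{equation}\label{eq:rules}
 \sigma_0\le n,\qquad
 \sigma_{k+l}(v*w)\le\sigma_k(v)+\sigma_l(w)+n,\qquad
 \sigma_{-k}=\sigma_k^* ,
\end{equation}
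and (S4) becomes
\begin{equation}\label{eq:LS}
 \sigma_1(b*v)<\sigma_1(v)+|b|\qquad(v\ne0).
\end{equation}

\subsection{Shelukhin's theorem}

For a Hamiltonian diffeomorphism $\psi$ with finitely many fixed points,
let
\[
 N(\psi)=\sum_{z\in\mathrm{Fix}\,\psi}\dim_{\F_2}HF^{\loc}(\psi,z;\F_2).
\]
Local Floer trajectories do not change cappings. Hence the dimension of
local Floer homology is the same for all coefficient systems.

\begin{thm}[{Shelukhin \cite[Theorem A]{Sh22}}]\label{thm:shelukhin}
Suppose that $V_\rho$ is a field for some coefficient system. If
$N(\psi)>\dim H^*(M;\F_2)$, then $\psi$ has infinitely many periodic
points.
\end{thm}

\begin{rem}
The statement in \cite{Sh22} allows any ground field and any semisimple
quantum cohomology, but is written for $\rho=1$. The proof applies with
the weights $\rho$. It has three steps.

(a) The finite bars in the Floer barcode are no longer than the spectral
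norm \cite{KS}. When $V_\rho$ is a field, this norm is bounded on the
Hamiltonian group \cite{EP}; the bound also follows from
\eqref{eq:rules}.

(b) The total length of the finite bars of $\psi^2$ is at least twice
that of $\psi$. This comes from Seidel's equivariant pair-of-pants
product \cite{Se}. It also uses the identification of the Tate complex of
$C\otimes C$ with the Frobenius twist of $C$.

(c) If $\psi$ has finitely many periodic points, then $N(\psi^k)$ is
bounded \cite{GG10}. Hence so is the number
$\frac12(N(\psi^k)-\dim H^*(M;\F_2))$ of finite bars.

Together these exclude finite bars for $\psi$. Each chain-level identity
in (a) and (b) is obtained from moduli spaces of curves in a fixed
relative homology class. It therefore survives weighting by the character
$\rho$, which changes neither actions nor indices. In (b) the Frobenius
now also acts on $K$. This is an extension of a trivially valued ground
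field, and it does not affect barcodes. Step (c) is local.
\end{rem}

\subsection{Quantum Steenrod squares}

Let $h$ have degree one and put $u=h^2$. Seidel and Wilkins \cite{SW}
attach to a homogeneous $b\in H^*(M;\F_2)$ an operator
\[
 \Sigma_b=\sum_A e^A\,\Sigma_{b,A}
\]
of degree $2|b|$, where $|e^A|=2c_1(A)$. The sum is over $A=0$ and
classes with $c_1(A)>0$. Each $\Sigma_{b,A}$ is an $\F_2[h]$-linear
endomorphism of $H^*(M;\F_2)[h]$. Since $M$ has only even cohomology,
only powers of $u$ occur. The operators have the following properties.
\begin{itemize}
\item[(Q1)] $\Sigma_{b,0}$ is the cup product with
$\sum_iSq^i(b)h^{|b|-i}$. Modulo $u$, the operator $\Sigma_b$ is the
quantum product with $b*b$.
\item[(Q2)] $\Sigma_b$ is additive in $b$. With the convention
$\Sigma_{e^Ab}=e^{2A}\Sigma_b$, we have
$\Sigma_b\Sigma_{b'}=\Sigma_{b*b'}$.
\item[(Q3)] $\Sigma_b$ commutes with the quantum connection
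$\nabla_D=u\,\partial_D+D*$ for every $D\in H^2(M;\Z)$. Here
$\partial_De^A=(D\cdot A)e^A$.
\end{itemize}
Except in the proof of Lemma~\ref{lem:divisor}, we specialize $e^A$ to
$q^{c_1(A)}$. The \emph{quantum Steenrod square} \cite{Wi1} is
$QS(b)=\Sigma_b(1)$. Setting $q=1$ turns it into an $\F_2$-linear map
$QS:V\to V[u]$.

On the Floer side we use only the trivial system. The
$\Z/2$-equivariant Floer homology $HF^{<t}_{\eq}(H^2)$ of \cite{Se} is
the homology of $CF^{<t}(H^2)[h]$ with a differential
$d+hd_1+h^2d_2+\cdots$. For degenerate $H$ one first perturbs $H$. By
monotonicity the differential is a finite sum, and for $t<\infty$ the
complex is finite-dimensional in each degree. The next two facts are due
to Seidel \cite{Se} and Wilkins \cite{Wi2}; see \cite{CGG,Sh20,Sh21} for
the action filtration.
\begin{itemize}
\item[(E1)] The equivariant PSS map identifies
$HF_{\eq}(H^2)=\varinjlim_tHF^{<t}_{\eq}(H^2)$ with $QH[h]$. Modulo $h$
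it is the usual PSS map.
\item[(E2)] If $2c(a,H)<t$, then $QS(a)$ lies in the image of
$HF^{<t}_{\eq}(H^2)$.
\end{itemize}

\section{General properties of maps with finitely many periodic points}
\label{sec:levels}

Throughout this section $M$ is admissible and quantum irreducible, and
$H$ generates a map $\varphi$ with finitely many periodic points. In
particular, the action spectrum of $H^k$ is discrete for $k\ne0$. We
bound the levels in \S\ref{ss:bounded} and describe the equivariant
filtration in \S\ref{ss:basis}. We then prove \eqref{eq:intro} in
\S\ref{ss:doubling} and draw the main consequence in
\S\ref{ss:obstruction}.

\subsection{Boundedness of the levels}\label{ss:bounded}

\begin{lem}\label{lem:perfect}
Let $k\neq0$. For every coefficient system, the maps
$HF^{<t}(H^k)\to HF(H^k)$ are injective. The set of values of $\sigma_k$
does not depend on the coefficient system.
\end{lem}

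\begin{proof}
Let $n_j^{<t}$ be the total dimension of the local Floer homology in
degree $j$ of all $q^l\bar z$ with action below $t$, where $\bar z$ runs
over the fixed points of $\varphi^k$ with one chosen capping each. Define
$n_j^{>t}$ similarly, and let $n_j$ be the sum of the two. For any
coefficient system, the long exact sequence and the Morse inequalities
give
\begin{equation}\label{eq:morse}
 \dim HF_j\le\dim HF_j^{<t}+\dim HF_j^{>t}\le n_j^{<t}+n_j^{>t}=n_j .
\end{equation}
Add these inequalities over two consecutive degrees. The left side
becomes $\dim H^*(M;\F_2)$ and the right side becomes $N(\varphi^k)$.
Theorem~\ref{thm:shelukhin}, applied to $\varphi^k$ with the generic
system, shows that the two are equal.

So equality holds throughout \eqref{eq:morse}, for every system. The
first equality gives injectivity. The second gives
$\dim HF_j^{<t}=n_j^{<t}$. Hence the dimensions of the sublevel spaces of
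$\sigma_k$ do not depend on the system.
\end{proof}

\begin{lem}\label{lem:bounded}
After adding a constant to $H$, there is a $C$ such that
$|\sigma_k(v)|\le C$ for all $k\ne0$ and all non-zero $v\in V$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:perfect} we may work with the generic system, for which
$V_\rho$ is a field. Let $s_k$ and $S_k$ be the least and the greatest
value of $\sigma_k$ on $V_\rho\setminus0$. Writing $v=(v*w^{-1})*w$ and
using \eqref{eq:rules}, we get $S_k\le s_k+2n$.

Products of non-zero elements are non-zero, so \eqref{eq:rules} also
gives $s_{k+l}\le s_k+s_l+n$. By duality, $s_{-l}=-S_l\le-s_l$. Therefore
\[
 s_k\le s_{k+l}+s_{-l}+n\le s_{k+l}-s_l+n .
\]
It follows that $|s_{k+l}-s_k-s_l|\le n$ for all $k,l\in\Z$. Thus
$s_k-\alpha k$ is bounded for some $\alpha\in\R$. Replace $H$ by
$H-\alpha/2$.
\end{proof}

We fix this normalization. For the rest of the section the coefficient
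system is the trivial one.

\subsection{The equivariant filtration}\label{ss:basis}

\begin{lem}\label{lem:basis}
Let $k\neq0$, and let $(e_i)$ be a $\sigma_{2k}$-orthogonal basis of $V$.
There is an $\F_2[u]$-basis $(\tilde e_i)$ of $V[u]$, with
$\tilde e_i\equiv e_i \pmod u$, which has the following property. If
$v\in V$ and $QS(v)=\sum_if_i(u)\tilde e_i$, then
\begin{equation}\label{eq:degree}
 2\deg f_i+\sigma_{2k}(e_i)\le2\sigma_k(v)+n
 \qquad\text{whenever } f_i\ne0 .
\end{equation}
\end{lem}

\begin{proof}
Filter the equivariant complex of $H^{2k}=(H^k)^2$ by powers of $h$.
Below action $t$, the first page of the resulting spectral sequence is
$HF^{<t}(H^{2k})[h]$. By Lemma~\ref{lem:perfect} it injects into the
first page for $t=\infty$. The latter spectral sequence has no further
differentials, by (E1). By induction on the page, neither has the former.

For finite $t$ the filtration is finite in each degree. So every class in
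$HF^{<t}(H^{2k})$ lifts to $HF^{<t}_{\eq}(H^{2k})$, and homogeneous lifts
of a basis generate this module over $\F_2[h]$.

Represent each $e_i$ by a homogeneous class in $QH$, denoted by the same
letter, and put $c_i=c(e_i,H^{2k})$. Choose $t_i>c_i$ so that
$(c_i,t_i]$ misses the action spectrum. Lift $e_i$ to
$HF^{<t_i}_{\eq}(H^{2k})$, and let $\tilde e_i\in QH[h]$ be the image of
this lift. The classes $q^le_i$ with $c_i-l<t$ form a basis of
$HF^{<t}(H^{2k})$. Consequently the image of $HF^{<t}_{\eq}(H^{2k})$ in
$QH[h]$ is spanned over $\F_2[h]$ by
\[
 \{q^l\tilde e_i\mid c_i-l<t\}.
\]
Letting $t\to\infty$, we see from (E1) that the $\tilde e_i$ generate
$QH[h]$ over $\F_2[q^{\pm1},h]$. Their number is the rank of this free
module, so they form a basis. They have even degree, and setting $q=1$
gives a basis of $V[u]$.

Now let $a\in QH$ be a homogeneous representative of $v$. By (E2),
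$QS(a)$ is a sum of terms $u^jq^l\tilde e_i$ with
\[
 c_i-l\le2c(a,H^k),\qquad 2j+2l+|e_i|=2|a| .
\]
For each such term,
\[
 2j+\sigma_{2k}(e_i)=2j+2c_i+|e_i|-n\le4c(a,H^k)+2|a|-n=2\sigma_k(v)+n.
 \qedhere
\]
\end{proof}

\subsection{Total levels of invariant subspaces}\label{ss:doubling}

Let $J\subset V=H^*(M;\F_2)$ be a graded subspace with homogeneous basis
$b_1,\dots,b_m$. Recall that $\delta(J)=\sum_j(|b_j|-n)$. We call $J$
\emph{invariant} if $QS(J)\subset J[u]$.

\begin{prop}\label{prop:doubling}
If $J$ is graded and invariant, then $\sigma_k[J]\ge\delta(J)$ for all
$k\ne0$.
\end{prop}

\begin{proof}
Put $w=b_1\wedge\dots\wedge b_m$. By invariance,
\[
 QS(b_1)\wedge\dots\wedge QS(b_m)=g(u)\,w
\]
for some $g\in\F_2[u]$. Before we set $q=1$, this determinant is a
homogeneous polynomial in $u$ and $q$ of cohomological degree
$\sum_j|b_j|$. At $q=0$ the map $QS$ is the total Steenrod square, by
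(Q1). That map is triangular for the grading, with diagonal entries
$u^{|b_j|/2}$. Hence
\begin{equation}\label{eq:g}
 2\deg g=\sum_j|b_j|=\delta(J)+mn .
\end{equation}

Choose $(e_i)$ and $(\tilde e_i)$ as in Lemma~\ref{lem:basis}, and expand
$w=\sum_Iw_I(u)\tilde e_I$ with $w_I\in\F_2[u]$. Reducing modulo $u$ and
applying Lemma~\ref{lem:linear}(i), we find $I$ such that
\[
 w_I(0)\ne0,\qquad\sum_{i\in I}\sigma_{2k}(e_i)=\sigma_{2k}[J].
\]

Let $v_1,\dots,v_m$ be a $\sigma_k$-orthogonal basis of $J$, and write
$QS(v_j)=\sum_if_{ij}\tilde e_i$. A change of basis over $\F_2$ has
determinant one, so $\bigwedge_jQS(v_j)=gw$. Comparing the coefficients
of $\tilde e_I$ gives
\[
 \det(f_{ij})_{i\in I,\,1\le j\le m}=g\,w_I .
\]
The right side is a non-zero polynomial of degree at least $\deg g$. The
degree of each term on the left is bounded by \eqref{eq:degree}. We
obtain
\[
 2\deg g+\sigma_{2k}[J]\le2\sigma_k[J]+mn .
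\]
By \eqref{eq:g}, this is the inequality \eqref{eq:intro}. If
$\sigma_k[J]<\delta(J)$ for some $k\neq 0$, iterating it gives
$\sigma_{2^rk}[J]\to-\infty$ as $r\to\infty$. This contradicts
Lemma~\ref{lem:bounded}.
\end{proof}

\subsection{The obstruction}\label{ss:obstruction}

\begin{prop}\label{prop:obstruction}
Under the assumptions of this section, there is no undeformed class $b$
for which $J=b\cup H^*(M;\F_2)$ is invariant.
\end{prop}

\begin{proof}
Suppose that $b$ is such a class, and let $m=\dim J>0$. Cup product with
$b$ is self-adjoint for the Poincar\'e pairing, so its kernel is
$J^\perp$. The formula
\[
 (b\cup v,\;b\cup v')\longmapsto\int_Mb\cup v\cup v'
\]
therefore defines a perfect pairing on $J$. It pairs degree $j$ with
degree $2n+|b|-j$, and so
\begin{equation}\label{eq:delta}
 2\delta(J)=m|b| .
\end{equation}

Apply Proposition~\ref{prop:doubling} with $k=1$ and with $k=-1$. By
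Lemma~\ref{lem:linear}(iii),
\[
 \sigma_1[J]\ge\delta(J),\qquad
 \sigma_1[V/J^\perp]=-\sigma_{-1}[J]\le-\delta(J).
\]
Since $b$ is undeformed, quantum multiplication by $b$ induces an
isomorphism $V/J^\perp\to J$. Apply \eqref{eq:LS} to a representative of
minimal level in each non-zero coset. This shows that the isomorphism
raises levels by strictly less than $|b|$. Lemma~\ref{lem:linear}(ii) and
\eqref{eq:delta} now give
\[
 \delta(J)\le\sigma_1[J]<\sigma_1[V/J^\perp]+m|b|
 \le-\delta(J)+2\delta(J),
\]
a contradiction.
\end{proof}

\section{Undeformed classes}\label{sec:undeformed}

We now remove the Steenrod square from the hypothesis of
Proposition~\ref{prop:obstruction} for two kinds of classes. No
Hamiltonian appears until \S\ref{ss:criterion}.

\subsection{The operator of a degree two class}

The next lemma is an elementary instance of the relation between quantum
Steenrod operations and $p$-curvature proposed by Lee \cite{Le}. The
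uniqueness argument follows \cite{SW}.

\begin{lem}\label{lem:divisor}
For admissible $M$ and $D\in H^2(M;\F_2)$,
\[
 \Sigma_D(v)=D*D*v+u\,D\cup v .
\]
\end{lem}

\begin{proof}
We keep the variables $e^A$ and lift $D$ to an integral class. Modulo two
we have $\partial_D^2=\partial_D$. For $A\ne0$, the divisor axiom shows
that the coefficient of $e^A$ in the operator $D*$ is divisible by
$D\cdot A$. Hence $[\partial_D,D*]=(D*)-(D\cup)$ modulo two. It follows
that
\[
 R:=\nabla_D^2+u\nabla_D=(D*)^2+u(D\cup).
\]
The quantum connection is flat, so $R$ commutes with every
$\nabla_{D'}$. By (Q3), so does
\[
 T=\Sigma_D-R=\sum_Ae^AT_A .
\]
By (Q1), $T_0=0$ and $T$ is divisible by $u$.

Suppose that $T\neq0$, and choose $A$ with $T_A\ne0$ and $c_1(A)$
minimal. The coefficient of $e^A$ in $[\nabla_{D'},T]=0$ reads
\[
 u\,(D'\cdot A)\,T_A+[D'\cup,T_A]=0 .
\]
Taking the commutator with $D'\cup$ is a nilpotent operation. So
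$D'\cdot A$ must be even for every $D'$. In particular $c_1(A)\ge2$, and
$T_A$ commutes with the cup product by every class of degree two. These
classes generate the cohomology, so $T_A$ is the cup product with
$T_A(1)$. But $T_A(1)$ is divisible by $u$ and has degree
$4-2c_1(A)\le0$. It therefore vanishes, a contradiction.
\end{proof}

\begin{lem}\label{lem:image}
Let $X$ be admissible. Let $b$ be an undeformed class which either has
degree two or is the point class $\pt$. Then $\Sigma_b$ maps
$H^*(X;\F_2)$ into $\bigl(b\cup H^*(X;\F_2)\bigr)[q,u]$.
\end{lem}

\begin{proof}
For $|b|=2$ this follows at once from Lemma~\ref{lem:divisor}.

Let $b=\pt$. For every $D\in H^2$ we have $D*\pt=0$. Hence
$\Sigma_D\Sigma_{\pt}=0$ by (Q2), and $\Sigma_D(\pt)=0$ by
Lemma~\ref{lem:divisor}. Write $\Sigma_{\pt}(v)=f(q,u)\,\pt+y$, where $y$
has no component along $\pt$. Then $\Sigma_D(y)=0$ for all $D$.

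If $y\ne0$, let $y_0\in H^*(X;\F_2)[u]$ be its non-zero coefficient of
lowest order in $q$. It satisfies $(D+u)\cup D\cup y_0=0$. Multiplication
by $D+u$ is injective, so $D\cup y_0=0$ for all $D$. Since $H^2$
generates the cohomology, Poincar\'e duality shows that $y_0$ is a
multiple of $\pt$. This contradicts the choice of $y$.
\end{proof}

\subsection{A criterion for the Conley conjecture}\label{ss:criterion}

\begin{thm}\label{thm:criterion}
Let $X$ and $Y$ be admissible and quantum irreducible, where $Y$ may be a
point. Suppose that the point class of $X$, or some non-zero class in
$H^2(X;\F_2)$, is undeformed. Then every Hamiltonian diffeomorphism of
$X\times Y$ has infinitely many periodic points.
\end{thm}

\begin{proof}
Put $M=X\times Y$. The K\"unneth formula for quantum cohomology
\cite[Chapter 11]{MS} gives
\[
 QH_{\univ}(M)=QH_{\univ}(X)\otimes_{\kk}QH_{\univ}(Y).
\]
A tensor product of domains over an algebraically closed field is a
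domain. So $M$ is quantum irreducible. If $b$ is the given class on $X$,
then $b\otimes1$ is undeformed on $M$. Let
$J=(b\otimes1)\cup H^*(M;\F_2)$.

Lemma~\ref{lem:divisor}, applied to $M$ and to $X$, gives
$\Sigma^M_{D\otimes1}=\Sigma^X_D\otimes\id$ for $D\in H^2(X;\F_2)$. By
induction on the degree, every cohomology class of $X$ is a quantum
polynomial in such classes with coefficients in $\F_2[q]$. So (Q2) gives
$\Sigma^M_{b\otimes1}=\Sigma^X_b\otimes\id$. By Lemma~\ref{lem:image},
this operator takes values in $J[q,u]$. For every $v$ we then have
\[
 QS\bigl((b\otimes1)\cup v\bigr)=QS\bigl((b\otimes1)*v\bigr)
 =\Sigma^M_{b\otimes1}\bigl(QS(v)\bigr)\in J[q,u].
\]
Thus $J$ is invariant. By Proposition~\ref{prop:obstruction}, $M$ has no
Hamiltonian diffeomorphism with finitely many periodic points.
\end{proof}

\section{Applications to del Pezzo surfaces}\label{sec:applications}

It remains to check the two hypotheses of Theorem~\ref{thm:criterion}. We
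treat irreducibility in \S\ref{ss:irreducible} and undeformed classes in
\S\ref{ss:parity}.

On a del Pezzo surface we identify $H_2$ with $H^2$ and write $x=c_1$.
For $x\cdot A\ge1$, let $N_A$ be the genus zero Gromov--Witten invariant
of class $A$ with $x\cdot A-1$ point constraints. On the blow-up of
$\CP^2$ at $r\le8$ points, let $L,E_1,\dots,E_r$ be the standard basis.
We use the following facts from G\"ottsche and Pandharipande \cite{GP}.
\begin{itemize}
\item[(G1)] $N_{E_i}=1$. Any other class $A=aL-\sum m_iE_i$ with
$N_A\neq0$ has $a>0$ and all $m_i\ge0$.
\item[(G2)] If $m_i=0$, then $N_A$ equals the corresponding invariant of
the surface with $E_i$ blown down.
\item[(G3)] $N_A$ is invariant under the Weyl group, and it counts
irreducible rational curves. In particular, $N_A\ne0$ implies
$A^2\ge x\cdot A-2$ by adjunction.
\end{itemize}

\subsection{Quantum irreducibility}\label{ss:irreducible}

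\begin{prop}\label{prop:irreducible}
Monotone toric manifolds and del Pezzo surfaces are quantum irreducible.
\end{prop}

\begin{proof}
Let $M$ be toric, with toric divisors $D_1,\dots,D_N$. Batyrev's
presentation \cite[\S11.3]{MS} describes $QH_{\univ}(M)$ by the classical
linear relations among the $D_i$ and the relations
$\prod_iD_i^{D_i\cdot A}=e^A$, the $D_i$ being units. The second family
of relations eliminates the variables $e^A$. What remains is
$\kk[D_1^{\pm1},\dots,D_N^{\pm1}]$ modulo linear forms. This is a
non-zero localization of a polynomial ring, hence a domain.

This covers $\CP^2$, $S^2\times S^2$ and the blow-up at one point. For
the blow-up at $r\ge2$ points we use the degeneration of the quantum
product found by Bayer \cite{Ba}. Write $e^A=z^ay_1^{m_1}\cdots
y_r^{m_r}$ and put
\[
 S=\kk[z^{\pm1}][y_1,\dots,y_r],\qquad Z_i=y_iE_i .
\]
Let $B_r\subset QH_{\univ}$ be the free $S$-module with basis
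$1,L,\pt,Z_1,\dots,Z_r$.

Consider a product of two of the classes $L,\pt,E_1,\dots,E_r$. By (G1),
a class $A\notin\{0,E_1,\dots,E_r\}$ contributes only if all $m_i\ge0$.
By the divisor axiom, its contribution to the coefficient of $E_i$
vanishes unless $m_i\ge1$. So this contribution lies in $B_r$, and so
does the classical term. The class $E_i$ contributes only to $E_i*E_i$,
where it gives $y_i^{-1}E_i$. It follows that $B_r$ is a subring and
that, modulo $y_iB_r$,
\[
 Z_i*Z_i\equiv Z_i,\qquad
 Z_i*L\equiv Z_i*\pt\equiv Z_i*Z_j\equiv0\quad(j\ne i).
\]
Together with (G2), this gives an isomorphism of rings
\begin{equation}\label{eq:bayer}
 B_r/y_iB_r\cong B_{r-1}\times S/(y_i),
\end{equation}
in which the second factor is generated by $Z_i$. Moreover,
$B_0=\kk[z^{\pm1}][L]/(L^3-z)$.

Let $B$ be the localization of $B_r$ at the prime $(y_1,\dots,y_r)$ of
$S$. It is finite and free over a regular local ring. By
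\eqref{eq:bayer}, its closed fibre is the product of fields
\[
 \kk(z^{1/3})\times\kk(z)^r .
\]
Hence $B$ is regular, and so it is a finite product of domains.

Denote its closed points by $P_0,P_1,\dots,P_r$, in the order of these
factors, and fix $i\ge1$. By \eqref{eq:bayer}, the quotient of $B$ by all
$y_j$ with $j\neq i$ has a localization of $B_1$ as a factor. The closed
points of that factor are $P_0$ and $P_i$. The ring $B_1$ is a domain by
the toric case. So $P_0$ and $P_i$ lie in the same connected component of
$\operatorname{Spec}B$. This holds for every $i$, and therefore $B$ is a
domain. The generic $V_\rho$ is a localization of $B$, so it is a field.
\end{proof}

\subsection{Curve counts modulo two}\label{ss:parity}

For $D,D'\in H^2(X_d)$, the divisor axiom gives
\begin{align}
 D*D'&=(D\cdot D')\,\pt
   +q\sum_{x\cdot A=1}N_A(D\cdot A)(D'\cdot A)\,A\notag\\
 &\qquad+q^2\sum_{x\cdot A=2}N_A(D\cdot A)(D'\cdot A),\label{eq:DD}\\
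 D*\pt&=q^2\sum_{x\cdot A=2}N_A(D\cdot A)\,A
   +q^3\sum_{x\cdot A=3}N_A(D\cdot A).\label{eq:Dpt}
\end{align}

Let $d\le5$, and let $\mathcal O$ be the set of classes with
$x\cdot A=j$ and $A^2=s$. The Weyl group preserves $\mathcal O$ and acts
absolutely irreducibly on $x^\perp\otimes\R$, which has dimension $9-d$;
see \cite[Chapter 8]{Do}. Therefore
\begin{equation}\label{eq:orbit}
 \sum_{A\in\mathcal O}(D\cdot A)\,A=\lambda D+\mu\,(x\cdot D)\,x .
\end{equation}
Taking the trace on $x^\perp$, and then putting $D=x$, we find
\[
 \lambda=\frac{|\mathcal O|\,(s-j^2/d)}{9-d},\qquad
 \lambda d+\mu d^2=|\mathcal O|\,j^2 .
\]
The line classes, $(j,s)=(1,-1)$, and the conic classes, $(j,s)=(2,0)$,
all have $N_A=1$. Their classical numbers give the following values.
\[
\begin{array}{c|c|r|r|r}
 d&\mathcal O&|\mathcal O|&\lambda&\mu\\ \hline
 4&\text{lines}&16&-4&2\\
 3&\text{conics}&27&-6&14\\
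 2&\text{conics}&126&-36&144\\
 1&\text{conics}&2160&-1080&9720
\end{array}
\]
In each of these four cases the sum \eqref{eq:orbit} vanishes modulo two.

\begin{prop}\label{prop:parity}
The point class of $X_d$ is undeformed for $d\le3$. The class $c_1$
modulo two is undeformed on $X_4$.
\end{prop}

\begin{proof}
By (G3) and the Hodge index theorem, a class with $N_A\ne0$ and
$x\cdot A=j$ satisfies
\begin{equation}\label{eq:range}
 j-2\le A^2\le j^2/d,\qquad A^2\equiv j\pmod 2 .
\end{equation}

Let $d\le3$, and consider the first sum in \eqref{eq:Dpt} modulo two. The
conic classes contribute zero, by the table. By \eqref{eq:range}, the
other classes that can occur are the following.
\begin{itemize}
\item[(i)] Classes with $A^2=2$, when $d\le2$. Each is equivalent under
the Weyl group to $3L-E_1-\dots-E_7$. So $N_A=12$, the number of rational
plane cubics through eight general points.
\item[(ii)] The class $A=2x$, when $d=1$.
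\end{itemize}
Both kinds contribute zero modulo two. Thus $D*\pt=q^3\ell(D)\cdot1$ for
a linear form $\ell$ on $H^2(X_d;\F_2)$.

The identity $D'*(D*\pt)=D*(D'*\pt)$ gives $\ell(D)D'=\ell(D')D$. Since
$\dim H^2\ge2$, this forces $\ell=0$. So $D*\pt=0$ for all $D$.

Now choose $D,D'$ with $D\cdot D'=1$. By \eqref{eq:DD} we can write
$\pt=D*D'+qD''+\varepsilon q^2$ with $D''\in H^2$ and
$\varepsilon\in\F_2$. Hence $\pt*\pt=\varepsilon q^2\pt$. The coefficient
of $\pt$ in $\pt*\pt$ is a sum of Gromov--Witten invariants with an
insertion of the unit, so it vanishes. Thus $\pt*\pt=0$, and $\pt$ is
undeformed.

Let $d=4$. The class $x$ is non-zero modulo two because $x\cdot E_1=1$.
By \eqref{eq:range}, the classes that occur with $j=1$ are the $16$ line
classes $E$. Those with $j=3$ have $A^2=1$. They are the $16$ classes
$x-E$, and each has $N_A=1$. Put $D=x$ in \eqref{eq:DD} and
\eqref{eq:Dpt}. All terms with $x\cdot A=2$ are even. Using the table we
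obtain, modulo two,
\[
 x*D'=(x\cdot D')\,\pt+q\sum_E(D'\cdot E)E=x\cup D',\qquad
 x*\pt=48q^3=0 .
\]
So $x$ is undeformed.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Proposition~\ref{prop:irreducible}, the surface $X_d$ and all factors
of $Y$ are quantum irreducible. So is $Y$, by the tensor product argument
in the proof of Theorem~\ref{thm:criterion}.
Proposition~\ref{prop:parity} supplies an undeformed class on $X_d$ of
the required kind, and Theorem~\ref{thm:criterion} applies.
\end{proof}

\subsection{An example}

We spell out the argument for the cubic surface $X_3$. The classes with
$x\cdot A=3$ and $N_A\neq0$ are the $72$ classes of twisted cubics, with
$N_A=1$, and the class $x$, with $N_x=12$. Over the integers,
\eqref{eq:Dpt} becomes
\[
 D*\pt=q^2\bigl(-6D+14(x\cdot D)\,x\bigr)+84q^3(x\cdot D).
\]
Many spheres pass through a general point, but their contributions cancel
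modulo two. With generic weights they no longer cancel, and the quantum
cohomology is a field.

Suppose that $\varphi$ had finitely many periodic points. The generic
weights would force $N(\varphi^k)=9$ for every $k\ne0$, and would bound
the normalized levels. The trivial weights would then give
$\sigma_{\pm1}(\pt)\ge2$, by Proposition~\ref{prop:doubling}. By duality
there would be a class $v$ with $\langle\pt,v\rangle=1$ and
$\sigma_1(v)\le-2$. Since $\pt*v=\pt$, inequality \eqref{eq:LS} would
give $\sigma_1(\pt)<2$, which is impossible.

\begin{rem}\label{rem:quintic}
Theorem~\ref{thm:criterion} does not apply with $X=X_5$. On this surface
$x*\pt=q^3$ modulo two, so neither $x$ nor $\pt$ is undeformed. For the
ten lines, \eqref{eq:orbit} holds with $\lambda=-3$ and $\mu=1$. Hence
the coefficient of $q$ in $D*x$ is $D+(x\cdot D)x$ modulo two, which
excludes every other non-zero $D\in H^2(X_5;\F_2)$. We do not know
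whether $X_5$ satisfies the Conley conjecture.
\end{rem}

\begin{thebibliography}{ChGG}

\bibitem[BX]{BX} S.~Bai and G.~Xu, \emph{Franks' dichotomy for toric
manifolds, Hofer--Zehnder conjecture, and pseudo-rotations beyond
spheres}, arXiv preprint, 2023.

\bibitem[Ba]{Ba} A.~Bayer, \emph{Semisimple quantum cohomology and
blowups}, Int. Math. Res. Not. (2004).

\bibitem[ChGG]{ChGG} M.~Chance, V.~Ginzburg and B.~G\"urel,
\emph{Action-index relations for perfect Hamiltonian diffeomorphisms},
J. Symplectic Geom. 11 (2013).

\bibitem[CGG]{CGG} E.~\c{C}ineli, V.~Ginzburg and B.~G\"urel, \emph{From
pseudo-rotations to holomorphic curves via quantum Steenrod squares},
Int. Math. Res. Not. (2022).

\bibitem[Do]{Do} I.~Dolgachev, \emph{Classical algebraic geometry: a
modern view}, Cambridge University Press, 2012.

\bibitem[EP]{EP} M.~Entov and L.~Polterovich, \emph{Calabi quasimorphism
and quantum homology}, Int. Math. Res. Not. (2003).

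\bibitem[FH]{FH} J.~Franks and M.~Handel, \emph{Periodic points of
Hamiltonian surface diffeomorphisms}, Geom. Topol. 7 (2003).

\bibitem[Gi]{Gi} V.~Ginzburg, \emph{The Conley conjecture}, Ann. of Math.
172 (2010).

\bibitem[GG09]{GG09} V.~Ginzburg and B.~G\"urel, \emph{Action and index
spectra and periodic orbits in Hamiltonian dynamics}, Geom. Topol. 13
(2009).

\bibitem[GG10]{GG10} V.~Ginzburg and B.~G\"urel, \emph{Local Floer
homology and the action gap}, J. Symplectic Geom. 8 (2010).

\bibitem[GG12]{GG12} V.~Ginzburg and B.~G\"urel, \emph{Conley conjecture
for negative monotone symplectic manifolds}, Int. Math. Res. Not. (2012).

\bibitem[GG19]{GG19} V.~Ginzburg and B.~G\"urel, \emph{Conley conjecture
revisited}, Int. Math. Res. Not. (2019).

\bibitem[GP]{GP} L.~G\"ottsche and R.~Pandharipande, \emph{The quantum
cohomology of blow-ups of $\mathbb P^2$ and enumerative geometry},
J. Differential Geom. 48 (1998).

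\bibitem[He]{He} D.~Hein, \emph{The Conley conjecture for irrational
symplectic manifolds}, J. Symplectic Geom. 10 (2012).

\bibitem[Hi]{Hi} N.~Hingston, \emph{Subharmonic solutions of Hamiltonian
equations on tori}, Ann. of Math. 170 (2009).

\bibitem[KS]{KS} A.~Kislev and E.~Shelukhin, \emph{Bounds on spectral
norms and barcodes}, Geom. Topol. 25 (2021).

\bibitem[Le]{Le} J.~H.~Lee, \emph{Quantum Steenrod operations of
symplectic resolutions}, arXiv preprint, 2023.

\bibitem[MS]{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves
and symplectic topology}, second edition, Amer. Math. Soc., 2012.

\bibitem[SZ]{SZ} D.~Salamon and E.~Zehnder, \emph{Morse theory for
periodic solutions of Hamiltonian systems and the Maslov index}, Comm.
Pure Appl. Math. 45 (1992).

\bibitem[Se]{Se} P.~Seidel, \emph{The equivariant pair-of-pants product
in fixed point Floer cohomology}, Geom. Funct. Anal. 25 (2015).

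\bibitem[SW]{SW} P.~Seidel and N.~Wilkins, \emph{Covariant constancy of
quantum Steenrod operations}, J. Fixed Point Theory Appl. 24 (2022).

\bibitem[Sh20]{Sh20} E.~Shelukhin, \emph{Pseudo-rotations and Steenrod
squares}, J. Mod. Dyn. 16 (2020).

\bibitem[Sh21]{Sh21} E.~Shelukhin, \emph{Pseudo-rotations and Steenrod
squares revisited}, Math. Res. Lett. 28 (2021).

\bibitem[Sh22]{Sh22} E.~Shelukhin, \emph{On the Hofer--Zehnder
conjecture}, Ann. of Math. 195 (2022).

\bibitem[Us]{Us} M.~Usher, \emph{Deformed Hamiltonian Floer theory,
capacity estimates and Calabi quasimorphisms}, Geom. Topol. 15 (2011).

\bibitem[Wi1]{Wi1} N.~Wilkins, \emph{A construction of the quantum
Steenrod squares and their algebraic relations}, Geom. Topol. 24 (2020).

\bibitem[Wi2]{Wi2} N.~Wilkins, \emph{Quantum Steenrod squares and the
equivariant pair-of-pants in symplectic cohomology}, arXiv preprint,
2018.

\end{thebibliography}

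\end{document}
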